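\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=magenta]{hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{remark}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Supp}{\mathit{Supp}}
\newcommand{\Homeo}{\textup{Homeo}^+}


\begin{document}

\title{Boundedly generated simple left orderable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every countable left orderable group embeds in a simple left orderable group that is a product of $22$ cyclic subgroups, and whose homology and bounded cohomology vanish in all positive degrees. In particular, there exist \emph{left orderable monsters} that are boundedly generated. We also prove that the groups $G_\rho$ of Hyde and Lodha are boundedly acyclic, which answers a question of Fournier-Facio and Lodha. The main tool is a \emph{closure theorem}: a group of homeomorphisms of the line can be boundedly generated near $+\infty$ while being closed under any countable family of operations that look only a bounded distance ahead.
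\end{abstract}

\vspace{0.4cm}

The first finitely generated simple left orderable groups were the groups $G_\rho$ of Hyde and Lodha \cite{HL}, indexed by quasi-periodic labellings $\rho$. Hyde, Lodha, Navas and Rivas \cite{HLNR} proved that these groups are uniformly perfect, and deduced that they are \emph{left orderable monsters}. This term designates a nontrivial finitely generated left orderable group whose actions on the line without global fixed points are all globally contracting. Matte Bon and Triestino \cite{MBT} found monsters independently.

Monsters arose from a comparison with higher rank lattices, and they lead one to ask how much algebraic and cohomological rigidity is compatible with an action on the line. We consider two strong forms of rigidity. A group is \emph{boundedly generated} if it is the product, as a set, of finitely many cyclic subgroups. It is \emph{boundedly acyclic} if its real bounded cohomology vanishes in every positive degree. We show that both can hold in a simple left orderable group, with no restriction on its subgroups.

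\begin{thm}\label{main}
Every countable left orderable group $\Lambda$ embeds in an infinite left orderable group $G$ with the following properties:
\begin{enumerate}
\item There are cyclic subgroups $C_1,\ldots,C_{22}$ such that $G=C_1C_2\cdots C_{22}$.
\item $G$ is simple. More precisely, if $f\neq 1$, then every element is a product of eight conjugates of $f^{\pm1}$. Every element is also a product of two commutators.
\item $H_n(G;\Z)=0$ and $H^n_b(G;\R)=0$ for all $n\geq 1$.
\end{enumerate}
The group $G$ is lattice ordered. If $\Lambda$ is lattice ordered, then the embedding can be chosen to preserve the lattice operations.
\end{thm}

Parts 1 and 2 concern $G$ as an abstract group, without the lattice operations. The dynamical consequence is as follows.

\begin{cor}\label{monster}
There are continuum many pairwise nonisomorphic left orderable monsters that are simple and boundedly generated, and all of whose actions on the circle have a global fixed point.
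\end{cor}

The groups $G_\rho$ are not boundedly generated (Remark \ref{notbg}). However, our proof of part 3 applies to them.

\begin{thm}\label{Grho}
For every quasi-periodic labelling $\rho$, the group $G_\rho$ is boundedly acyclic.
\end{thm}

The absence of homogeneous quasimorphisms on $G_\rho$ was shown in \cite{HLNR}, and the vanishing of $H^2_b$ is due to Fournier-Facio and Lodha \cite{FL}. Theorem \ref{Grho} answers both parts of their question.

\begin{question}
(\cite[Question 1.4]{FL}) Can a finitely generated left orderable group be boundedly acyclic without being indicable? Is $G_\rho$ boundedly acyclic?
\end{question}

\begin{remark}
Infinite simple boundedly generated groups were constructed by Muranov \cite{Mu} using small cancellation methods. Darbinyan and Steenbock \cite{DS} embedded every countable left orderable group in a finitely generated simple one, and Fedorynski and Lodha \cite{FeL} proved that $G_\rho$ is uniformly simple. Twisted Brin--Thompson groups give finitely generated simple groups that are boundedly acyclic \cite{WWZZ} and acyclic \cite{PW}, but they have torsion. There are finitely presented monsters \cite{FLZ}, and those examples have infinite dimensional $H^2_b$. We make no claim about finite presentability.
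\end{remark}

For lattices, bounded generation has served as an obstruction: Lifschitz and Morris \cite{LM} used it to prove that many nonuniform lattices do not act on the line. Some boundedly generated arithmetic groups, such as $\mathrm{PSL}_2(\Z[\frac12])$, act on the circle, and so have left orderable central extensions. These extensions are neither simple nor monsters.

To state the result behind Theorem \ref{main}, let $\B$ be the group of all $g\in\Homeo(\R)$ for which
$$|g|=\sup_{x\in\R}|x\cdot g-x|$$
is finite.

\begin{defn}\label{causal}
A map $\Phi:\B^n\to\B$, where $n\geq0$, is a \emph{causal operation} if for every $D$ there is an $R\geq 0$ such that the following hold for the tuples $(g_1,\ldots,g_n)$ with all $|g_i|\leq D$:
\begin{enumerate}
\item $|\Phi(g_1,\ldots,g_n)|\leq R$.
\item For every $x\in\R$, the restriction of $\Phi(g_1,\ldots,g_n)$ to $(-\infty,x]$ is determined by the restrictions of the $g_i$ to $(-\infty,x+R]$.
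\end{enumerate}
\end{defn}

No continuity is required. Constants, multiplication, inversion, and the pointwise maximum $\vee$ and minimum $\wedge$ are causal. So is any composition of causal operations.

\begin{thm}\label{closure}
Let $\mathcal O$ be a countable set of causal operations. There are a countable subgroup $\Gamma<\B$ closed under $\mathcal O$, and cyclic subgroups $C_1,\ldots,C_{22}<\Gamma$, such that every element of $\Gamma$ coincides near $+\infty$ with an element of $C_1\cdots C_{22}$.
\end{thm}

It is classical that a given sequence of transformations can be stored in a few generators and retrieved by commutators. This goes back to Neumann and Neumann \cite{NN}; see also Galvin \cite{Ga} and, for homeomorphisms, Le Roux and Mann \cite{LRM}. Here the sequence to be stored is the list of all elements of the group under construction, and so it depends on the generator that stores it. We remove this circularity by storing each element sufficiently far to the right of the place where it acts.

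\section{Preliminaries}

Groups act on the right. We write $g^h=h^{-1}gh$ and $[g,h]=ghg^{-1}h^{-1}$. The open set of points moved by a homeomorphism $g$ is $\Supp(g)$, so that $\Supp(g^h)=\Supp(g)\cdot h$.

A countable group is left orderable exactly when it embeds in $\Homeo([0,1])$ \cite{DNR}. Holland's theorem \cite{Ho} states that every lattice ordered group embeds, with its lattice operations, in the automorphism group of a totally ordered set $\Omega$. In particular, it is left orderable. If the group is countable, we may take $\Omega$ to be countable and nonempty, and identify the lexicographic product $\Omega\times\mathbf Q$ with $\mathbf Q\cap(0,1)$. This gives an embedding in $\Homeo([0,1])$ that preserves $\vee$ and $\wedge$.

An action on the line is \emph{globally contracting} if it is semiconjugate to a minimal action in which every bounded interval can be sent into every nonempty open interval. Suppose that a finitely generated group has an orientation preserving action on the line without global fixed points which is not globally contracting. Then the group either surjects onto $\Z$ or acts minimally on the circle \cite[Section 3.5]{DNR}.

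The group $G$ will be obtained by ignoring certain subsets of the line. Consider the families of subsets of $\R$ which do not contain $\R$, and are closed under subsets, finite unions and the operation $X\mapsto X+[-1,1]$. The sets that are bounded above form such a family. By Zorn's lemma it lies in a maximal one, which we fix. Its members are called \emph{negligible}, and \emph{almost everywhere} means outside a negligible set.

\begin{lem}\label{syndetic}
If $X$ is not negligible, then $\R\setminus(X+[-r,r])$ is negligible for some $r$.
\end{lem}

\begin{proof}
The subsets of the sets $Y\cup(X+[-r,r])$, with $Y$ negligible and $r\geq0$, form a strictly larger family with the three closure properties. By maximality it contains $\R$.
\end{proof}

Elements of $\B$ preserve negligibility. Hence equality almost everywhere is a congruence for the group and lattice operations, and the quotient $\overline\B$ is a lattice ordered group. We use the same letter for a homeomorphism and its class.

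If $\Supp(g)\cap\Supp(h)$ is negligible, then $g$ and $h$ commute in $\overline\B$. Indeed, $x\cdot gh=x\cdot hg$ whenever none of $x$, $x\cdot g$, $x\cdot h$ lies in this intersection.

We turn to cohomology. For a $G$-set $V$, let $C^p(V)^G$ be the space of bounded $G$-invariant real functions on $V^{p+1}$, with the supremum norm and the differential
$$\delta\omega(x_0,\ldots,x_{p+1})=\sum_i(-1)^i\omega(x_0,\ldots,\widehat{x_i},\ldots,x_{p+1}).$$
The cohomology of $C^\bullet(G)^G$ is $H^\bullet_b(G;\R)$. We use two standard facts.

\begin{lem}\label{standard}
Let $p\geq1$.
\begin{enumerate}
\item If $\alpha,\beta:X\to V$ are $G$-maps and $\omega\in C^p(V)^G$ is a cocycle, then $\beta^*\omega-\alpha^*\omega$ has an invariant primitive of norm at most $p\|\omega\|$.
\item Let $\omega\in C^p(G)^G$. Suppose that for every finite $E\subset G$ there is a $b\in C^{p-1}(G)^G$ with $\|b\|\leq M$ and $\delta b=\omega$ on $E^{p+1}$. Then $\omega$ has an invariant primitive of norm at most $M$.
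\end{enumerate}
\end{lem}

\begin{proof}
In part 1, the primitive is
$$(x_0,\ldots,x_{p-1})\mapsto\sum_{i=0}^{p-1}(-1)^i\omega\big(\alpha(x_0),\ldots,\alpha(x_i),\beta(x_i),\ldots,\beta(x_{p-1})\big).$$
Part 2 holds because the closed ball of radius $M$ is compact for pointwise convergence.
\end{proof}

\begin{defn}
A group $K$ is \emph{displaceable} if for each finitely generated $H<K$ there is a $d\in K$ such that $H$ commutes with $H^{d^n}$ for all $n\geq1$. It is \emph{binate} if for each finitely generated $H<K$ there are a homomorphism $\psi:H\to K$ and a $d\in K$ such that $\psi(h)=h\,\psi(h)^d$ for all $h\in H$.
\end{defn}

Binate groups are \emph{acyclic}, that is, their integral homology vanishes in positive degrees. This is Berrick's form \cite{Be} of an argument of Mather \cite{Ma}. Displaceable groups are boundedly acyclic \cite{CFLM}. We need a uniform version of this, which we deduce from Monod's theorem \cite[Theorem 3]{Mo} that the restricted wreath product $P\wr\Z$ is boundedly acyclic for every group $P$.

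\begin{lem}\label{uniform}
For each $p\geq1$ there is a constant $\kappa_p$ such that, for every displaceable group $K$, every cocycle $\omega\in C^p(K)^K$ has an invariant primitive of norm at most $\kappa_p\|\omega\|$.
\end{lem}

\begin{proof}
Let $P$ be the direct sum of one finitely generated group of each isomorphism type. Monod's theorem and the open mapping theorem give a constant $\kappa_p$ that works for $P\wr\Z$.

Let $H<K$ be finitely generated. As $K$ is displaceable, the inclusion of $H$ factors as
$$H\longrightarrow P\wr\Z\longrightarrow H\wr\Z\longrightarrow K.$$
So the restriction of $\omega$ to $H$ has an $H$-invariant primitive of norm at most $\kappa_p\|\omega\|$. Extend it to a $K$-invariant cochain that vanishes on the orbits missing $H^p$, and apply part 2 of Lemma \ref{standard}.
\end{proof}

Finally, we recall the groups $G_\rho$. A \emph{labelling} is a map $\rho$ on $\frac12\Z$ taking values in $\{\mathtt a,\mathtt a^{-1}\}$ at the integers and in $\{\mathtt b,\mathtt b^{-1}\}$ elsewhere. It is \emph{quasi-periodic} if each finite subword occurs in every sufficiently long subword, and the formal inverse of each finite subword also occurs.

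Let $\sigma$ be an isometry $x\mapsto\epsilon x+n$, with $\epsilon=\pm1$ and $n\in\Z$. We call $\sigma$ a \emph{$k$-match at $x$} if
$$\rho(y\cdot\sigma)=\rho(y)^\epsilon\qquad\text{for all }y\in\tfrac12\Z\text{ with }|y-x|\leq k.$$
A homeomorphism $f$ is \emph{$\rho$-local} if there is a $k$ such that $x\cdot\sigma f=x\cdot f\sigma$ whenever $\sigma$ is a $k$-match at $x$. A set $X$ is $\rho$-local if there is a $k$ such that $x\cdot\sigma\in X$ whenever $\sigma$ is a $k$-match at a point $x\in X$.

An increasing homeomorphism between intervals is \emph{dyadic} if it is piecewise linear, its breakpoints form a locally finite subset of $\Z[\frac12]$, its slopes are powers of $2$, and it sends dyadic rationals to dyadic rationals. Any two nondegenerate compact intervals with dyadic endpoints are related by such a map. In this language, the characterisation proved in \cite{HLNR} reads as follows.

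\begin{thm}\label{char}
If $\rho$ is quasi-periodic, then $G_\rho$ is the group of all $\rho$-local dyadic homeomorphisms of $\R$.
\end{thm}

The generators of $G_\rho$ in \cite{HL} are bi-Lipschitz and lie in $\B$, so the same is true of all its elements.

\section{Special elements in $\B$}

Fix the intervals $I=[\frac49,\frac59]$ and $J=[\frac13,\frac23]$. A homeomorphism is \emph{$L$-periodic} if it commutes with $x\mapsto x+L$. A \emph{progression} is a set $i+L\Z$ with $i,L\in\Z$ and $L\geq1$. We choose the following elements of $\B$.

\begin{enumerate}
\item A $1$-periodic element $s$ with $0\cdot s=1$ and $\frac13\cdot s>\frac53$. Then $m\cdot s^n=m+n$ for $m,n\in\Z$, and the intervals $(J\cdot s^n)-n\subset(0,1)$, for $n\in\Z$, are pairwise disjoint.
\item For each integer $L\geq1$, an $L$-periodic element $v_L$ with support $L\Z+(\frac13,\frac23)$ and with $\frac49\cdot v_L>\frac59$. The intervals $I\cdot v_L^n$ are then pairwise disjoint. We write $v=v_1$.
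\item For each progression $S=i+L\Z$ and each rational $0<\varepsilon<L/2$, an $L$-periodic element $u_{S,\varepsilon}$ that fixes $S+[-\varepsilon,\varepsilon]$ pointwise and moves all other points to the right.
\end{enumerate}

We need one more element, whose powers contract periodic families of intervals at arbitrarily large scales.

\begin{lem}\label{contraction}
There is a $z\in\B$ such that, for every power of two $L\geq2$ and every integer $k\geq1$,
$$[(k-1)L+1,\,kL]\cdot z^{L^2}\subset kL+I.$$
\end{lem}

\begin{proof}
For an integer $m\geq1$, let $\ell(m)$ be the largest power of two dividing $m$. Let $\mu$ be the measure obtained from Lebesgue measure by adding, for each $m\geq 1$, a mass $\ell(m)^2$ spread uniformly over $m+I$. Define $x\cdot z>x$ by $\mu([x,x\cdot z])=1$. Then $z$ is a homeomorphism and $|z|\leq1$.

Let $x\in[(k-1)L+1,kL]$. Since $\ell((k-1)L+m)=\ell(m)$ for $0<m<L$, we have
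$$\mu([x,kL+\tfrac49])\leq L+\sum_{m=1}^{L-1}\ell(m)^2=L+\frac{L(L-1)}2\leq L^2.$$
On the other hand, $\mu([x,kL+\frac59])\geq\ell(kL)^2\geq L^2$. So $x\cdot z^{L^2}\in kL+I$.
\end{proof}

We call the countably many elements $s$, $v_L$, $u_{S,\varepsilon}$ and $z$ \emph{special}. In the next two lemmas, $\Gamma<\B$ is any subgroup that contains the special elements and is closed under $\vee$ and $\wedge$.

\begin{lem}\label{truncation}
Let $g\in\Gamma$ with $|g|\leq D$, and let $L>4D+4$ be an even integer. There is an $h\in\Gamma$ that is the identity on $L\Z+[-1,1]$ and coincides with $g$ on
$$X=\tfrac L2+L\Z+[-D-1,D+1].$$
\end{lem}

\begin{proof}
The interval $\frac L2+[-2D-1,2D+1]$ lies in $(1,L-1)$. So some positive power $u$ of $u_{L\Z,1}$ sends its left endpoint beyond its right endpoint. For $x\in X$ it follows that
$$x\cdot u^{-1}\leq x-D\leq x\cdot g\leq x+D\leq x\cdot u.$$
Take $h=(g\vee u^{-1})\wedge u$.
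\end{proof}

\begin{lem}\label{decomposition}
Let $g\in\Gamma$. For every sufficiently large power of two $L$, there are $f_1,f_2\in\Gamma$, supported in $(L\Z+I)\cup(-\infty,L^2]$, such that
$$g=\big(z^{L^2}f_1z^{-L^2}\big)\big(s^{-L/2}z^{L^2}f_2z^{-L^2}s^{L/2}\big).$$
\end{lem}

\begin{proof}
Take $h$ as in Lemma \ref{truncation}. If $y\in\frac L2+L\Z+[-1,1]$, then $y\cdot g^{-1}\in X$, and hence $h^{-1}g$ fixes $y$. So both $h_1=h$ and $h_2=s^{L/2}(h^{-1}g)s^{-L/2}$ are the identity on $L\Z+[-1,1]$. Put $f_i=z^{-L^2}h_iz^{L^2}$ and apply Lemma \ref{contraction}.
\end{proof}

To write $f_1$ and $f_2$ as commutators we use Anderson's infinite repetition \cite{An}, which we formulate as a causal operation.

\begin{defn}\label{repetition}
Let $R\geq1$ be an integer and let $h,d\in\B$. A component $C$ of $\Supp(d)$ is \emph{good} if its length is at most $R$, if $C\cdot h=C$, and if the sets
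$$(C\cap\Supp(h))\cdot d^n,\qquad n\geq0,$$
are pairwise disjoint. We define $\Theta_R(h,d)$ to be $h^{d^n}$ on the $n$th of these sets, for every good $C$, and to be the identity elsewhere.
\end{defn}

This map consists of increasing homeomorphisms of pairwise disjoint open intervals of length at most $R$, so it belongs to $\B$. It preserves each component of $\Supp(d)$, and its restriction to a component depends only on the restrictions of $h$ and $d$ to that component. Thus $\Theta_R$ is causal. On each good component, $\theta=\Theta_R(h,d)$ satisfies
\begin{equation}\label{swindle}
\theta=h\,\theta^d,\qquad\text{equivalently}\qquad h=[\theta,d^{-1}].
\end{equation}
Note that if $d=v_L$ and $h$ is the identity on $kL+(J\setminus I)$, then the interior of $kL+J$ is good.

\section{Closure under causal operations}

In this section we build the generator that stores all the elements of the group, and prove the closure theorem.

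\begin{prop}\label{storage}
Let $w_1,w_2,\ldots:\B\to\B$ be causal operations. There are $t\in\B$ and integers $p_1,p_2,\ldots$ such that, for each $n$, the element $s^{p_n}ts^{-p_n}$ satisfies the following:
\begin{enumerate}
\item It preserves $k+J$ for every $k\in\Z$.
\item It coincides with $\Theta_1(w_n(t),v)$ on $k+J$ for every integer $k\geq0$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $R_n$ be the constant of Definition \ref{causal} for $w_n$ and $D=1$. Choose integers $p_1<p_2<\cdots$ with $p_n\geq R_n+1$. By the choice of $s$, the intervals
$$J_{n,k}=(k+J)\cdot s^{p_n}\subset(k+p_n,\,k+p_n+1),\qquad n\geq1,\ k\in\Z,$$
are pairwise disjoint.

We define homeomorphisms $t_0,t_1,\ldots$ fixing $\Z$, starting with $t_0=\mathrm{id}$. Given $t_m$, consider the finitely many pairs $(n,k)$ with $k\geq0$ and $k+p_n=m$. On the corresponding intervals $J_{n,k}\subset(m,m+1)$, put
$$t_{m+1}=s^{-p_n}\,\Theta_1(w_n(t_m),v)\,s^{p_n}.$$
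Elsewhere, put $t_{m+1}=t_m$. The displayed map preserves $J_{n,k}$, and by induction $t_m$ is the identity on $[m,\infty)$. So $t_{m+1}$ is a homeomorphism.

Let $t$ be the homeomorphism that coincides with $t_m$ on $(-\infty,m]$ for every $m$. It is supported in the union of the $J_{n,k}$ and preserves each of them, which gives part 1.

Fix $n$ and $k\geq0$, and put $m=k+p_n$. Since $|t|,|t_m|\leq1$, causality shows that $w_n(t)$ and $w_n(t_m)$ coincide on $(-\infty,m-R_n]$. This half-line contains $k+J$, because
$$k+1=m-p_n+1\leq m-R_n.$$
Hence $\Theta_1(w_n(t),v)$ and $\Theta_1(w_n(t_m),v)$ coincide on $k+J$, which gives part 2.
\end{proof}

\begin{proof}[Proof of Theorem \ref{closure}]
Add to $\mathcal O$ the group operations, the lattice operations and the special elements. Let $w_1,w_2,\ldots$ list all the maps $\B\to\B$ given by terms in one variable and the operations of $\mathcal O$. They are causal. Take $t$ from Proposition \ref{storage} and define
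$$\Gamma=\{w_n(t)\mid n\geq1\}.$$
This is a countable group that contains $t$ and is closed under $\mathcal O$.

Suppose that $f=w_n(t)$ is supported in the union of $\Z+I$ and a set bounded above. Put $p=p_n$ and $\alpha=s^pts^{-p}$. As $\alpha$ preserves each interval $k+J$, the commutator $[\alpha,v^{-1}]$ is supported in $\Z+J$. By Proposition \ref{storage} and \eqref{swindle}, it coincides with $f$ on $k+J$ for all large $k$. Therefore
$$f=s^p\,t\,s^{-p}\,v^{-1}\,s^p\,t^{-1}\,s^{-p}\,v\qquad\text{near }+\infty.$$
The right side lies in the product of eight cyclic subgroups
$$P=\langle s\rangle\langle t\rangle\langle s\rangle\langle v\rangle\langle s\rangle\langle t\rangle\langle s\rangle\langle v\rangle.$$
By Lemma \ref{decomposition}, every element of $\Gamma$ coincides near $+\infty$ with an element of
$$\langle z\rangle\,P\,\langle z\rangle\,\langle s\rangle\,\langle z\rangle\,P\,\langle z\rangle\,\langle s\rangle,$$
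which is a product of $22$ cyclic subgroups.
\end{proof}

\section{A criterion for acyclicity}

Both of our vanishing results follow from the next proposition. The first step of its proof is the usual computation of bounded cohomology from an action with boundedly acyclic stabilisers, as in Monod and Nariman \cite{MN}. The second step allows us to conclude without describing the orbits of that action.

\begin{prop}\label{criterion}
Let a group $G$ act on a set $V$, and assume the following:
\begin{enumerate}
\item[(a)] The pointwise stabiliser of each nonempty finite subset of $V$ is displaceable.
\item[(b)] For each finite $F\subset G$ there are $\xi,\eta\in V$ such that every $f\in F$ coincides on $\xi\cdot F$ with an element of $G$ that fixes $\eta$.
\end{enumerate}
Then $G$ is boundedly acyclic. If the stabilisers in (a) are also acyclic, then $G$ is acyclic.
\end{prop}

\begin{proof}
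For $\xi\in V$, let $o_\xi:G\to V$ be the orbit map $g\mapsto\xi\cdot g$.

\medskip
{\bf Step 1}: \emph{The map $o_\xi^*:C^\bullet(V)^G\to C^\bullet(G)^G$ induces an isomorphism in cohomology.}

Let $D^{p,q}(V)$ be the double complex of bounded invariant functions on $G^{p+1}\times V^{q+1}$. We claim that the augmented complexes
\begin{gather}
0\to C^p(G)^G\to D^{p,0}(V)\to D^{p,1}(V)\to\cdots\label{rows}\\
0\to C^q(V)^G\to D^{0,q}(V)\to D^{1,q}(V)\to\cdots\label{columns}
\end{gather}
are exact. For \eqref{rows}, a contracting homotopy inserts $\xi\cdot g_0$ as the first $V$-variable.

Exactness of \eqref{columns} at its first two terms is clear. For $p\geq1$, choose orbit representatives in $V^{q+1}$. An element of $D^{p,q}(V)$ is then a uniformly bounded family of cochains in the spaces $C^p(G)^K$, where $K$ runs over the stabilisers of the representatives. Let $\omega\in C^p(G)^K$ be a cocycle and let $r:G\to K$ be a $K$-equivariant map. By Lemma \ref{uniform}, $r^*(\omega|_K)$ has a $K$-invariant primitive of norm at most $\kappa_p\|\omega\|$. By Lemma \ref{standard}, $\omega-r^*(\omega|_K)$ has one of norm at most $p\|\omega\|$. These bounds do not depend on $K$, so \eqref{columns} is exact.

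The same argument applies with $G$ in place of $V$. So, for both $D(V)$ and $D(G)$, each augmentation induces an isomorphism onto the cohomology of the total complex. The map $D(V)\to D(G)$ given by $o_\xi$ extends the identity of the first term of \eqref{rows}, and hence is an isomorphism in total cohomology. On the first term of \eqref{columns} it restricts to $o_\xi^*$. This proves Step 1.

\medskip
{\bf Step 2}: \emph{$G$ is boundedly acyclic.}

Let $p\geq1$ and let $E\subset G$ be finite. Take $\xi,\eta$ from (b) for $F=E\cup E^{-1}E$, and for $\mathbf g=(g_0,\ldots,g_{j})$ put
$$c(\mathbf g)=(\eta,\ \xi\cdot g_0,\ \ldots,\ \xi\cdot g_{j}).$$
If $\mathbf g$ and $\mathbf gf$ both lie in $E^p$, then $f\in F$. The element provided by (b) sends $c(\mathbf g)$ to $c(\mathbf gf)$. In other words:
\begin{equation}\label{cone}
\text{for }\mathbf g\in E^p,\text{ the orbit of }c(\mathbf g)\text{ depends only on the orbit of }\mathbf g.
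\end{equation}

Fix $\xi_0\in V$, independently of $E$. By Step 1, every class in $H^p_b(G;\R)$ is represented by $o_{\xi_0}^*\omega$ for a cocycle $\omega\in C^p(V)^G$. By \eqref{cone}, the function $\mathbf g\mapsto\omega(c(\mathbf g))$ on $E^p$ extends to a $b\in C^{p-1}(G)^G$ with $\|b\|\leq\|\omega\|$. The identity $\delta\omega=0$ gives $\delta b=o_\xi^*\omega$ on $E^{p+1}$.

Now apply part 1 of Lemma \ref{standard} to $o_\xi$ and $o_{\xi_0}$. We obtain an invariant cochain of norm at most $(p+1)\|\omega\|$ whose coboundary equals $o_{\xi_0}^*\omega$ on $E^{p+1}$. The bound does not depend on $E$, so the class vanishes by part 2 of the same lemma.

\medskip
{\bf Step 3}: \emph{If the stabilisers are acyclic, then so is $G$.}

By Shapiro's lemma, the complex $\Z[V^{\bullet+1}]$ is a resolution of $\Z$ by modules with no higher $G$-homology. So every $o_\xi$ induces an isomorphism from $H_\bullet(G;\Z)$ to the homology of the coinvariants of this complex.

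A class in $H_p(G;\Z)$, with $p\geq1$, is represented by a chain $\gamma$ supported in $E^{p+1}$ for some finite $E$, such that $\partial\gamma$ vanishes in the coinvariants. With $\xi$ and $c$ as in Step 2,
$$\partial c(\gamma)=o_\xi(\gamma)-c(\partial\gamma).$$
By \eqref{cone}, the last term vanishes in the coinvariants. So $o_\xi$ kills the class, which is therefore zero.
\end{proof}

\section{The epilogue}

We now assemble the proofs of the main results. Simplicity requires one more family of operations, which locate and enlarge intervals displaced by a given element.

\begin{defn}
Let $L\geq2$ be an even integer, let $Q_k=[kL-\frac L2,kL+\frac L2]$ for $k\in\Z$, and let $f\in\B$. Suppose that the interior of $Q_k$ contains a nondegenerate compact interval $U$ with $U\cdot f\subset Q_k\setminus U$. Then we choose an increasing homeomorphism of $Q_k$ that sends $kL+J$ onto such an interval. The choice is made once and for all, as a function of $L$, $k$ and the restriction of $f$ to $Q_k$. If there is no such $U$, we choose the identity of $Q_k$. Together these maps define $\Xi_L(f)\in\B$.
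\end{defn}

The operation $\Xi_L$ is causal, with $R=L$.

\begin{proof}[Proof of Theorem \ref{main}]
Embed $\Lambda$ in $\Homeo([0,1])$, preserving the lattice operations if they are given, and extend its elements $1$-periodically. Let $\mathcal O$ consist of these elements, the special elements, $\vee$, $\wedge$, and all the operations $\Theta_R$ and $\Xi_L$. Let $\Gamma$ be given by Theorem \ref{closure}, and let $G$ be its image in $\overline\B$.

The group $G$ is lattice ordered, and hence left orderable. The support of a nontrivial periodic homeomorphism is not negligible, since a bounded neighbourhood of it is $\R$. So $\Lambda$ and $\langle s\rangle$ embed in $G$.

\medskip
{\bf Part 1.} This follows from Theorem \ref{closure}, because sets bounded above are negligible.

\medskip
{\bf Part 2.} Let $f,g\in\Gamma$, with $f\neq1$ in $G$. By Lemma \ref{syndetic}, the set $Y=\R\setminus(\Supp(f)+[-r,r])$ is negligible for some $r$. Apply Lemma \ref{decomposition} to $g$, with $L>2(r+|f|)$, and put $\theta_i=\Theta_1(f_i,v_L)$. By \eqref{swindle},
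$$f_i=[\theta_i,v_L^{-1}]\quad\text{in }G\qquad(i=1,2).$$
In particular, $g$ is a product of two commutators. Both $\theta_i$ and $v_L$ are supported in $X=L\Z+J$.

Let $e=\Xi_L(f)$ and $f'=efe^{-1}$. If $kL\notin Y$, then $f$ moves a point within distance $r$ of $kL$, and a small interval $U$ around that point satisfies $U\cdot f\subset Q_k\setminus U$. For these $k$, the definition of $e$ gives
$$(kL+J)\cdot f'\subset Q_k\setminus(kL+J).$$
Hence $X\cap(X\cdot f')$ is negligible, and $\theta_i^{f'}$ commutes with $v_L$ in $G$.

We finish with the classical double commutator argument (see \cite{An}). The element $\beta_i=\theta_i(\theta_i^{f'})^{-1}$ is a product of two conjugates of $f^{\pm1}$, and
$$f_i=[\theta_i,v_L^{-1}]=[\beta_i,v_L^{-1}]\quad\text{in }G.$$
So each $f_i$ is a product of four conjugates of $f^{\pm1}$, and $g$ is a product of eight.

\medskip
{\bf Part 3.} For a progression $S$, let $A_S$ be the subgroup of elements of $G$ that fix almost every point of $S+[-\varepsilon,\varepsilon]$ for some $\varepsilon>0$. Let $V$ be the disjoint union of the coset spaces $A_S\backslash G$. We verify the hypotheses of Proposition \ref{criterion}.

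For (b), represent the elements of $F$ by homeomorphisms in $\Gamma$ of displacement at most $D$. Choose an even integer $L>4D+4$, and let $\xi$ and $\eta$ be the trivial cosets of $A_{L/2+L\Z}$ and $A_{L\Z}$ respectively. Given $f\in F$, let $h$ be obtained from $f$ by Lemma \ref{truncation}. Then $h$ fixes $\eta$. For $g\in F$, the maps $gh$ and $gf$ coincide on $\frac L2+L\Z+[-1,1]$. So $\xi\cdot gh=\xi\cdot gf$, as required.

It remains to show that each stabiliser
$$K=A_{S_1}^{g_1}\cap\cdots\cap A_{S_m}^{g_m},\qquad m\geq1,\ g_i\in\Gamma,$$
is displaceable and binate. Let $H<K$ be finitely generated. There is a rational $0<\varepsilon<\frac12$ such that every element of $H$ fixes almost every point of
$$U=\bigcup_{i=1}^m(S_i+[-\varepsilon,\varepsilon])\cdot g_i.$$
Let $u_i$ be a positive power of $u_{S_i,\varepsilon/2}$ that sends the complement of $S_i+[-\varepsilon,\varepsilon]$ into $S_i+[-\varepsilon,-\frac\varepsilon2)$, and put
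$$d=u_1^{g_1}\wedge\cdots\wedge u_m^{g_m}.$$
This element moves no point to the left, and it fixes each set $(S_i+[-\frac\varepsilon2,\frac\varepsilon2])\cdot g_i$ pointwise. So $d\in K$, and the components of $\Supp(d)$ have length at most some integer $R$.

If $x\notin U$, then $x\cdot d$ lies in an interval $(y+[-\varepsilon,-\frac\varepsilon2))\cdot g_i$, for some $i$ and some $y\in S_i$. This interval is contained in $U$, and $d$ maps it into itself. Consequently:
\begin{equation}\label{wandering}
\text{the sets }(\R\setminus U)\cdot d^n,\ n\geq0,\text{ are pairwise disjoint.}
\end{equation}
Up to negligible sets, the elements of $H$ are supported in $\R\setminus U$. So $H$ commutes with $H^{d^n}$ for all $n\geq1$, and $K$ is displaceable.

Now let $h\in\Gamma$ represent an element of $H$, so that $Y_h=U\cap\Supp(h)$ is negligible. By \eqref{wandering}, all the fixed points of $d$ lie in $U$. Let $C$ be a component of $\Supp(d)$ whose closure misses $Y_h$. Then $h$ fixes the endpoints of $C$ and every point of $C\cap U$, so $C$ is good by \eqref{wandering}. On $C$, the map $\Theta_R(h,d)$ equals $h^{d^n}$ on $(C\setminus U)\cdot d^n$ for each $n\geq0$, and the identity elsewhere.

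This description is multiplicative in $h$. The union of the remaining components is negligible, and changing $h$ on a negligible set changes $\Theta_R(h,d)$ only on a bounded neighbourhood of that set. Hence $\psi(h)=\Theta_R(h,d)$ defines a homomorphism $H\to G$. Its image lies in $K$, because $\Theta_R(h,d)$ is supported in $\Supp(d)$. Finally, $\psi(h)=h\,\psi(h)^d$ holds on the good components by \eqref{swindle}, and both sides fix every point outside $\Supp(d)\cup Y_h$. So it holds in $G$, and $K$ is binate.
\end{proof}

\begin{proof}[Proof of Corollary \ref{monster}]
Let $G$ be as in Theorem \ref{main}. The outer terms of the exact sequence
$$\mathrm{Hom}(G,\R/\Z)\to H^2_b(G;\Z)\to H^2_b(G;\R)$$
vanish, so $H^2_b(G;\Z)=0$. Every action of $G$ on the line or the circle preserves orientation, since $G$ is perfect. By Ghys \cite{Gh}, a circle action whose bounded integral Euler class vanishes has a global fixed point. Thus every action of $G$ on the circle has one. As $G$ does not surject onto $\Z$, it is a monster.

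There are continuum many isomorphism types of finitely generated left orderable groups \cite{HL}, and a countable group contains only countably many of them. Varying $\Lambda$ therefore produces continuum many groups $G$.
\end{proof}

For the rest of the article, fix a quasi-periodic labelling $\rho$. A \emph{net} is a $\rho$-local, locally finite subset of $\Z[\frac12]$ that meets every interval of some fixed length. Nonempty finite unions of nets are nets. So are the images of nets under elements of $G_\rho$, since these elements are $\rho$-local, dyadic and of bounded displacement. Nets will play the role of progressions.

\begin{lem}\label{sparse}
For every integer $L\geq1$ there is a net $S\subset\Z$ whose distinct points are more than $L$ apart.
\end{lem}

\begin{proof}
A reflection $\sigma:x\mapsto n-x$, with $n\in\Z$, cannot satisfy $\rho(y\cdot\sigma)=\rho(y)^{-1}$ at its centre $y=n/2$. It follows that $\rho$ is not periodic. Indeed, an occurrence of the inverse of a full period would give a reflection satisfying this identity everywhere.

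Choose $k\geq L$ so large that every interval of length $2k$ contains an occurrence of every subword of $\rho$ with $2L+1$ letters. Let $S$ be the set of points $0\cdot\sigma$, where $\sigma$ is a $k$-match at $0$. It is $\rho$-local, and it has bounded gaps by quasi-periodicity.

Suppose that $n,n'\in S$ and $0<|n-n'|\leq L$. Some $k$-match at $n$ sends $n$ to $n'$. It is not a reflection, since the centre would be within distance $k$ of $n$. So $\rho(y+n'-n)=\rho(y)$ for $|y-n|\leq k$. By the choice of $k$ this holds for all $y\in\frac12\Z$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Grho}]
For a net $S$, let $A_S$ be the subgroup of elements of $G_\rho$ that fix $S+[-\varepsilon,\varepsilon]$ pointwise for some $\varepsilon>0$. We apply Proposition \ref{criterion} to the disjoint union of the spaces $A_S\backslash G_\rho$.

\medskip
{\bf Condition (a).} We have $A_S\cap A_{S'}=A_{S\cup S'}$. Also $A_S^g=A_{S\cdot g}$, as $g$ is bi-Lipschitz. So it suffices to show that each $A_S$ is displaceable.

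Let $H<A_S$ be finitely generated, and choose a dyadic $\varepsilon>0$ such that $H$ fixes $S+[-\varepsilon,\varepsilon]$ pointwise. For each dyadic $\ell>2\varepsilon$, choose a dyadic homeomorphism $d_\ell$ of $[0,\ell]$, supported in $(\frac\varepsilon2,\ell-\frac\varepsilon2)$, with $\varepsilon\cdot d_\ell=\ell-\varepsilon$. For $\ell\leq2\varepsilon$, let $d_\ell$ be the identity.

Let $C$ be the closure of a component of $\R\setminus S$, and let $\ell$ be its length. Mark the midpoint of $C$ if it lies in $\frac12\Z$, and otherwise mark the integer nearest to the midpoint. Identify $C$ with $[0,\ell]$ by the increasing isometry if the label of the marked point has exponent $+1$, and by the decreasing isometry otherwise. Let $d$ act on $C$ as $d_\ell$ under this identification.

For large $k$, a $k$-match at a point of $C$ sends $C$ to another such interval, and respects both the marked points and the identifications. So $d$ is $\rho$-local, and $d\in A_S$ by Theorem \ref{char}. In each $C$, every positive power of $d$ moves the support of $H$ off itself. Thus $H$ commutes with $H^{d^n}$ for all $n\geq1$.

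\medskip
{\bf Condition (b).} Let $F\subset G_\rho$ be finite, and let $D$ be an integer with $|f|\leq D$ for all $f\in F$. By Lemma \ref{sparse}, there is a net $S\subset\Z$ whose points are more than $4D+8$ apart. The set $S'=S+\{-2D-3,\,2D+3\}$ is also a net. Let $\xi$ and $\eta$ be the trivial cosets of $A_S$ and $A_{S'}$ respectively.

Given $f\in F$, define $h$ to be $f$ on $S+[-D-1,D+1]$, and the identity outside $S+(-2D-2,2D+2)$. Around each $n\in S$ two intervals remain, and each must be mapped onto a prescribed nondegenerate interval with dyadic endpoints. Parametrise both the source and the target by length, in the direction away from $n$, and use a dyadic homeomorphism that depends only on their two lengths.

This rule is symmetric under reflections, so $h$ is $\rho$-local. By Theorem \ref{char} it lies in $G_\rho$. It fixes $S'+[-1,1]$ pointwise, and hence it fixes $\eta$. For $g\in F$, the maps $gh$ and $gf$ coincide on $S+[-1,1]$, so $\xi\cdot gh=\xi\cdot gf$.
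\end{proof}

\begin{remark}\label{notbg}
Each element of $G_\rho$ has a fixed point in every sufficiently long interval \cite{HL}. So displacement is uniformly bounded on each cyclic subgroup, and hence on any finite product of cyclic subgroups. As the orbits of $G_\rho$ are unbounded, the group is not boundedly generated. In Theorem \ref{main}, the unbounded displacements are supplied by the powers of $s$ and $z$.
\end{remark}

\end{document}
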